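\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cla*}{Claim}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\tr}{tr}
\usepackage{hyperref}

\begin{document}
\title{Ancient solutions of curvature flows\\ with pinching and arbitrary dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that pinched ancient solutions of isotropic curvature flows can have arbitrary finite-dimensional dynamics. Let $n\ge7$ be odd and $\alpha\ge1$. After an arbitrarily small perturbation, any smooth flow on a closed manifold describes the change of shape in a family of closed convex ancient solutions in $\R^{n+1}$, for a suitable smooth, symmetric, uniformly elliptic speed homogeneous of degree $\alpha$. The solutions contract to a point and are as strongly pinched as we like. In particular, there are such flows with convex breathers, with singularities of chaotic shape, and without any entropy.
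\end{abstract}

\section{Introduction}

We consider closed convex hypersurfaces $M_t=X(M,t)$ of $\R^{n+1}$, $n\ge2$, which contract according to
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-f(\kappa_1,\dots,\kappa_n)\,\nu ,
\end{equation}
where $\nu$ is the outer normal and $\kappa_1\le\dots\le\kappa_n$ are the principal curvatures. By a \emph{speed of degree} $\alpha>0$ we mean a function $f$ with the following properties.
\begin{description}
\item[(H1)] $f$ is smooth, symmetric and homogeneous of degree $\alpha$ on an open symmetric cone which contains the positive cone $\Gamma_+$.
\item[(H2)] All the derivatives $\partial f/\partial\kappa_i$ are positive.
\end{description}
The flow is then parabolic and isotropic: the speed depends neither on the position nor on the normal. A solution is \emph{ancient} if it exists for all sufficiently negative times. Blow-up limits are ancient, so these solutions govern the shapes that can be seen at a singularity.

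For the classical speeds only one shape is seen. Huisken \cite{H} proved that convex hypersurfaces become round under mean curvature flow, and Andrews \cite{A1} extended this to many convex or concave speeds of degree one. Correspondingly, a closed convex ancient mean curvature flow with uniformly pinched principal curvatures is a shrinking sphere \cite{HS,HH}. Nonlinear speeds were treated by Langford and Lynch \cite{LL} and by Risa and Sinestrari \cite{RS}. The results of the latter paper can be collected as follows; $H$, $K$ and $\mathring h$ denote the mean curvature, the Gauss curvature and the trace-free second fundamental form.

\begin{thm}[\cite{RS}]\label{known}
A closed convex ancient solution of \eqref{flow} with $\kappa_n\le C\kappa_1$ is a shrinking sphere in each of these cases:
\begin{enumerate}
\item $\alpha=1$ and $f$ is convex or concave;
\item $f=K^{\alpha/n}$ with $\alpha>n/(n+2)$;
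\item $\alpha>1$ and $|\mathring h|^2\le\eta H^2$, where $\eta>0$ depends on $n$, $\alpha$ and a bound for the second derivatives of $f$.
\end{enumerate}
\end{thm}

Some restriction on $\alpha$ is needed, because ellipsoids shrink homothetically under the affine normal flow \cite{A2}. For $\alpha\ge1$ it is less clear what the assumptions on $f$ are needed for. Andrews \cite{A3} showed that they can be dropped for surfaces: every speed of degree one makes convex surfaces round, and so does every speed of degree $\alpha>1$ if initially $\kappa_2/\kappa_1\le1+2/(\alpha-1)$. In higher dimensions, convexity or smoothness can be lost for some speeds \cite{AMZ}, while hypersurfaces that are pinched enough in terms of $f$ become round \cite{AM}.

Where pinching estimates fail, the usual strategy is to find a monotone entropy and to classify the self-similar solutions. This was carried out for powers of the Gauss curvature in \cite{AGN,BCD}, and Luo, Wei, Zhang and Zhou \cite{LWZZ} have recently found an entropy for the $\sigma_k$-curvature flows. Gao, Li and Wang \cite{GLW} classified the strictly convex shrinkers of inverse concave speeds of high degree, with a view to the open problem of the asymptotic behaviour for general speeds. An entropy also excludes \emph{breathers}, that is, solutions which return to an earlier shape without being self-similar. See \cite{MM} for closed mean curvature flows, and \cite{T} for noncompact breathers.

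Our purpose is to show that, for general speeds, pinched ancient solutions admit no classification of this kind. Their shapes need not converge, and can evolve in as complicated a way as the orbits of any finite-dimensional flow. This already happens in $\R^8$, for every degree $\alpha\ge1$. The paper is organized as follows.

In Section 2 we state the main result, Theorem \ref{main}. Given an odd $n\ge7$ and a vector field on a closed manifold of any dimension, it provides a speed and a family of pinched convex hypersurfaces, no two of them similar, on which the rescaled flow acts as an arbitrarily small perturbation of that vector field. The speed is a power of the mean curvature outside an arbitrarily thin cone around the umbilic ray. As consequences we obtain closed convex breathers, and singularities whose shape follows an Anosov flow. We are not aware of earlier examples of either phenomenon for an isotropic flow \eqref{flow}.

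In Section 3 we construct a non-round profile from an isoparametric function. Its normalized curvature vectors are pairwise incomparable, so they lie on a level set of a monotone function. This way of producing an equation, as well as the use of isoparametric functions, comes from the work of Nadirashvili, Tkachev and Vl\u adu\c t on singular solutions of Hessian equations \cite{NV,NTV}. We then use the freedom in the gradient of the monotone function to give the linearized operator a kernel of large dimension.

In Section 4 we prescribe the flow on a centre manifold. The general scheme, including the role of algebraically independent eigenfunctions, is that of Pol\'a\v cik and his coauthors for semilinear parabolic equations \cite{P,PR,DP}. Here neither the position nor the solution itself may enter the nonlinearity. We overcome this by reading off, from the principal curvatures alone, one coordinate on the profile, the value of a perturbation and one of its second derivatives.

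\section{Pinched ancient solutions with prescribed dynamics}

Two hypersurfaces are \emph{similar} if they differ by an isometry and a dilation. We set
\[
\beta=\frac1\alpha,\qquad c=1+\beta,\qquad \rho(t)=\big((1+\alpha)|t|\big)^{\frac1{1+\alpha}} .
\]
A smooth symmetric function on $\R^n$ will also be evaluated on symmetric endomorphisms, through their eigenvalues. The resulting function is smooth, and its derivative at a diagonal matrix is diagonal, with the partial derivatives as entries \cite{G}.

\begin{thm}\label{main}
Let $n\ge7$ be odd and $\alpha\ge1$. Let $\xi$ be a smooth vector field on a closed manifold $Q$, let $r\ge1$ be an integer and let $\eta>0$. Then there are a speed $f$ of degree $\alpha$, a number $\omega>0$, a $C^r$ vector field $\tilde\xi$ with $\|\tilde\xi-\xi\|_{C^r}<\eta$, and a continuous family $\{\Sigma_q\}_{q\in Q}$ of smooth, closed, strictly convex hypersurfaces of $\R^{n+1}$, with the following properties.
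\begin{enumerate}
\item For every integral curve $q:\R\to Q$ of $\tilde\xi$, the hypersurfaces
\[
M_t=\rho(t)\,\Sigma_{q(-\omega\log\rho(t))},\qquad t<0,
\]
form an ancient solution of \eqref{flow} which contracts to a point.
\item Every $\Sigma_q$ satisfies $|\mathring h|^2\le\eta H^2$, and $\Sigma_q$ is not similar to $\Sigma_{q'}$ if $q\ne q'$.
\item The speed is defined on $\{H>0\}$ and equals $(H/n)^\alpha$ where $|\mathring h|^2\ge\eta H^2$. It satisfies $\partial f/\partial\kappa_i\le\Lambda\,\partial f/\partial\kappa_j$ for all $i,j$, with $\Lambda$ depending only on $n$, $\alpha$ and $\dim Q$.
\end{enumerate}
\end{thm}

Thus every dynamical phenomenon that survives small perturbations occurs among pinched ancient solutions. We record two instances.

\begin{cor}\label{cor}
Let $n\ge7$ be odd, $\alpha\ge1$ and $\eta>0$.
\begin{enumerate}
\item Some speed of degree $\alpha$ has a closed convex breather with $|\mathring h|^2\le\eta H^2$. More precisely, there is $R>1$ such that $M_{R^{1+\alpha}t}=R\,M_t$ for all $t<0$, while $M_t$ and $M_{t'}$ are not similar if $1<t'/t<R^{1+\alpha}$. For this speed, no dilation invariant functional is strictly decreasing along all convex solutions that are not self-similar.
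\item Some speed of degree $\alpha$ has infinitely many such breathers, no two with a shape in common. It also has a solution with the same pinching whose rescalings accumulate, as $t\to0$, at every member of a three-dimensional family of pairwise non-similar hypersurfaces.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $\eta$ is small. For the first part take a nowhere vanishing field on the circle. A dilation invariant functional has the same value on $M_t$ and on $M_{R^{1+\alpha}t}$. For the second part take the geodesic flow on the unit tangent bundle of a closed hyperbolic surface. It has infinitely many closed orbits and a dense forward orbit, and it is structurally stable \cite{KH}, so $\tilde\xi$ has these properties too.
\end{proof}

\begin{rmk}
The speeds in Theorem \ref{main} are constructed for the purpose. They depend on $\eta$, in agreement with part 3 of Theorem \ref{known}. We prove nothing about particular speeds such as $H^\alpha$, about the remaining dimensions $n\ge3$, or about the stability of the solutions.
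\end{rmk}

The rest of the paper is the proof of Theorem \ref{main}. From now on $n\ge7$ is odd and $0<\beta\le1$.

\subsection{The rescaled flow}

We describe a speed through one of its level sets, magnified around the umbilic point $\mathbf 1=(1,\dots,1)$. A function $G:\R^n\to\R$ is \emph{admissible}, with constants $L$ and $\Lambda$, if it is smooth and symmetric, satisfies $0<\partial_iG\le\Lambda\,\partial_jG$ for all $i,j$, and is a fixed positive multiple of $\sum y_i$ on $\{|y|\ge L\}$.

\begin{lem}\label{speed}
Let $G$ be admissible and $0<\epsilon<1/L$. There is a speed $f$ of degree $\alpha$ on $\{H>0\}$ such that, for $\kappa\in\Gamma_+$ and $a>0$,
\begin{equation}\label{level}
f(\kappa)=a^\alpha\quad\Longleftrightarrow\quad G\Big(\frac{\mathbf 1-\kappa/a}{\epsilon}\Big)=0 .
\end{equation}
It satisfies $\partial_if\le\Lambda\,\partial_jf$, and equals $(H/n)^\alpha$ where $|\mathring h|\ge\epsilon LH/n$.
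\end{lem}

\begin{proof}
For $\kappa\in\Gamma_+$, the expression on the right of \eqref{level} has positive derivative in $a$. It is negative for small $a$ and positive for large $a$. Its unique zero $a(\kappa)$ is smooth, symmetric and homogeneous of degree one, and $\partial_ia=a\,\partial_iG/\sum_j\kappa_j\partial_jG$. If $|\mathring h|\ge\epsilon LH/n$, then $a=H/n$ is this zero, since the argument of $G$ has then norm at least $L$ and sum zero. On $\{H>0\}\setminus\Gamma_+$ we have $|\mathring h|\ge H/n$, so $a$ extends smoothly by $H/n$. We set $f=a^\alpha$.
\end{proof}

Let $\nabla$ be the connection of $\Sn$. If $u$ is the support function of a strictly convex hypersurface, the principal curvatures are the eigenvalues of $(\nabla^2u+uI)^{-1}$, and \eqref{flow} is equivalent to $u_t=-f$. Write $u=\rho(t)U(z,\tau)$ with $\tau=-\log\rho(t)$. Since $\dot\rho=-\rho^{-\alpha}$, the flow becomes
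\[
f\big((\nabla^2U+UI)^{-1}\big)=U-U_\tau .
\]
For $U=1+\epsilon V$ and the speed of Lemma \ref{speed}, this is the equation
\begin{equation}\label{resc}
G(\cY)=0,\qquad \cY:=\frac1\epsilon\Big(I-(U-U_\tau)^{-\beta}(\nabla^2U+UI)^{-1}\Big).
\end{equation}
The endomorphism $\cY$ is a smooth function of $(\epsilon,V,V_\tau,\nabla^2V)$, also across $\epsilon=0$, and
\begin{equation}\label{expand}
\cY=\nabla^2V+(cV-\beta V_\tau)I+O(\epsilon).
\end{equation}

\section{Speeds adapted to an isoparametric function}

Write $n=2m-1$ with $m\ge4$, and identify $\R^{n+1}$ with $\mathbb C^m$. By the singular value decomposition, every $z\in\Sn$ has the form
\[
z=e^{i\varphi}\,O\,(\cos\theta\,e_1+i\sin\theta\,e_2),\qquad O\in O(m),\quad 0\le\theta\le\frac\pi4 ,
\]
and then $\sum z_j^2=e^{2i\varphi}\cos2\theta$. Thus $s=\cos4\theta$ is the restriction of a polynomial. Its level sets form a classical isoparametric family. By Whitney's theorem on even functions \cite{W}, for a function of $\theta$ the following are equivalent: it is smooth on $\Sn$; it extends smoothly and evenly across $0$ and $\pi/4$; it is a smooth function of $s\in[-1,1]$.

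We call a function \emph{invariant} if it is unchanged by $O(m)$ and by complex conjugation. It is then a function of $(\theta,\varphi)$, even and $\pi$-periodic in $\varphi$. For $j=1,\dots,4$ we set $k_j=\cot(\theta+(j-1)\pi/4)$, so that $k_1>k_2>k_3>k_4$ for $0<\theta<\pi/4$ and $k_j'=-1-k_j^2$. We also set
\[
m_0=m_2=m_4=1,\quad m_1=m_3=m-2,\qquad g_1=g_3=0,\quad g_j=\frac{1+k_j^2}4\quad(j=2,4).
\]

\begin{lem}\label{hess}
Where $0<\theta<\pi/4$, there is an orthonormal frame diagonalizing $\nabla^2\theta$ which consists of $\partial_\theta$ and, for $j=1,\dots,4$, of $m_j$ vectors $E$ such that
\[
\nabla^2W(E,E)=k_jW_\theta+g_jW_{\varphi\varphi}
\]
for all $O(m)$-invariant $W$. The vectors $(1)$, $(k_j)$, $(k_j^2)$, $(g_j)$ are a basis of $\R^4$.
\end{lem}

\begin{proof}
It suffices to work along the unit speed geodesic $z=\cos\theta\,e_1+i\sin\theta\,e_2$. For $j=1$ and $j=3$ take the Killing fields of the rotations in the planes $(e_2,e_a)$ and $(e_1,e_a)$, $a\ge3$. For $j=2$ and $j=4$ take $iz\mp Jz$, where $J$ generates the rotations from $e_1$ to $e_2$. Along the geodesic they equal
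\[
i\sin\theta\,e_a,\qquad \cos\theta\,e_a,\qquad (\cos\theta\pm\sin\theta)(ie_1\mp e_2).
\]
So each of these fields is $Z=\ell(\theta)E$, where the $E$ are constant orthonormal vectors and $\ell'/\ell=k_j$. Since $Z$ commutes with $\nabla\theta$, we get $\nabla_E\nabla\theta=k_jE$. The acceleration of the orbit of $Z$ lies in the real span of $e_1$ and $ie_2$, hence $\nabla_ZZ=-\ell\ell'\partial_\theta$. Finally, $ZZW=0$ for $j=1,3$, while $ZZW=W_{\varphi\varphi}$ and $\ell^{-2}=g_j$ for $j=2,4$. This proves the first statement. A direct computation gives
\begin{equation}\label{ident}
\big((k_j-k_1)(k_j-k_3)\big)_{j=1,\dots,4}=\frac4{\sin2\theta}\,(0,-g_2,0,g_4),
\end{equation}
and the second statement follows.
\end{proof}

\subsection{The profile}

Let $v=v(\theta)$ be smooth on $\Sn$, with $p:=-v'>0$ on $(0,\pi/4)$, and put $\mu=p'/p$. By Lemma \ref{hess}, the endomorphism
\[
A=\nabla^2v+cvI
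\]
has the eigenvalues $R_0=cv-p\mu$ and $R_j=cv-pk_j$, with multiplicities $m_0,\dots,m_4$. We have $R_1<R_2<R_3<R_4$ on $(0,\pi/4)$ and
\begin{equation}\label{Rprime}
R_j'=-p\,\big(\beta+\mu k_j-k_j^2\big),\qquad j=1,\dots,4 .
\end{equation}
For a polynomial $P$ in one variable, $\tr P(A)$ is a smooth function of $s\in[-1,1]$. We denote its derivative at $s$ by $D_s(P)$.

\begin{prop}\label{profile}
We can choose $v$ and $\theta_1\in(0,\pi/4)$ so that:
\begin{enumerate}
\item if $0\le\theta<\theta'\le\pi/4$, then one of the ordered eigenvalues of $A$ is strictly larger at $\theta'$ than at $\theta$, and another is strictly smaller;
\item for each $s\in[-1,1]$ there are polynomials $P_\pm$, with positive derivative on the spectrum of $A$ at $s$, such that $\pm D_s(P_\pm)>0$;
\item $R_0,\dots,R_4$ are distinct for $0<\theta\le\theta_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\theta_1=\beta/40$ and $\theta_0=\beta\theta_1/4$. We prescribe $\mu=\zeta\cot\theta-\tan\theta$, where $\zeta$ is a smooth function on $[0,\pi/4)$ such that:
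\begin{itemize}
\item $\zeta=1-\theta^2$ near $0$, and $\beta/2\le\zeta<1$ on $(0,\theta_0]$;
\item $\zeta=\beta/2$ on $[\theta_0,\theta_1]$, and $\zeta\le\beta/2$ on $[\theta_1,\pi/4)$;
\item $\zeta'=0$ wherever $\zeta=0$;
\item $\mu=-(\pi/4-\theta)^{-1}$ near $\pi/4$.
\end{itemize}
Then $p=\exp\int\mu$ extends to a smooth odd function about both endpoints, with simple zeros there. Hence $v=-\int p$ is smooth on $\Sn$, and the $R_j$ are smooth on $[0,\pi/4]$. By \eqref{Rprime},
\[
R_1'=p\big((1-\zeta)\cot^2\theta+1-\beta\big)>0,\qquad R_3'=p\,(\zeta-\beta)
\]
on $(0,\pi/4)$. Since $\zeta<1$, we have $\mu<k_1$ and so $R_0>R_1$. On $(0,\theta_1]$ we have $\mu\ge\frac\beta2\cot\theta_1-1>1>k_2>0$. Therefore $R_1<R_0<R_2$ and $R_2'<0$ there, which proves 3.

To prove 1, note that the smallest eigenvalue is $R_1$, which is strictly increasing. If $\theta'\le\theta_1$, the $m$-th eigenvalue is $R_2$ at both points, and it strictly decreases. Suppose that $\theta'>\theta_1$. Depending on the position of $R_0$, the value $R_3$ occupies the places $m,\dots,2m-3$ or the places $m+1,\dots,2m-2$. As $m\ge4$, the $(m+1)$-th eigenvalue is always $R_3$. It is strictly decreasing on $[\theta_0,\pi/4]$. For $\theta\le\theta_0$ we use that $p$ increases on $(0,\theta_1]$ and find
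\[
R_3(\theta_1)-R_3(\theta)\le\int_0^{\theta_0}p-\frac\beta2\int_{\theta_0}^{\theta_1}p\le p(\theta_0)\Big(\theta_0-\frac\beta2(\theta_1-\theta_0)\Big)<0 .
\]
So $R_3(\theta')<R_3(\theta)$ in all cases.

We prove 2, using that the first two derivatives of a polynomial can be prescribed at finitely many points. In the interior, $D_s(P)$ is a fixed nonzero multiple of $\sum_{j=0}^4m_jP'(R_j)R_j'$. We make this sum positive by taking $P'$ large at $R_1$ and equal to $1$ at the other eigenvalues. We make it negative by taking $P'$ large at $R_2$ if $\theta\le\theta_1$, and at $R_3$ if $\theta>\theta_1$. In the last case $R_0$ may coincide with $R_3$. This does no harm: $R_0-R_3=-p\zeta\cot\theta$, so that $R_0'=R_3'<0$ at such points.

At an endpoint, $D_s(P)$ is a fixed nonzero multiple of
\[
\frac{d^2}{d\theta^2}\tr P(A)=\sum_{j=0}^4m_j\big(P'(R_j)R_j''+P''(R_j)(R_j')^2\big).
\]
Here $R_2'(0)=-p'(0)\ne0$ and $R_1'(\pi/4)=-p'(\pi/4)\ne0$. We take $P'=1$ on the spectrum and obtain either sign by the choice of $P''$.
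\end{proof}

\subsection{Extension to a monotone function}

We fix this $v$. Let $S\subset\R^n$ be the compact set of all eigenvalue vectors of $A$, in all orderings. The curve $s\mapsto(\tr A,\dots,\tr A^n)$ is injective by part 1 of Proposition \ref{profile}. It is immersed by part 2, because every $\tr P(A)$ is a polynomial in its components. Hence there is a smooth symmetric function $\sigma$ on $\R^n$ with
\[
\sigma(A)=s .
\]

A \emph{tangent family} is a family of polynomials $P_s$ of bounded degree, smooth in $s\in[-1,1]$, with $D_s(P_s)=0$. Its \emph{weights} are the functions $a_j=m_jP_s'(R_j)$, $j=0,\dots,4$. The family is \emph{positive} if all $a_j>0$ and $\sum a_j=1$. For $0<\theta<\pi/4$, tangency means that
\begin{equation}\label{tangent}
\sum_{j=0}^4a_jR_j'=0 .
\end{equation}
On a compact subinterval of $(0,\theta_1]$, any smooth functions $a_j$ satisfying \eqref{tangent} are the weights of a tangent family, by Lagrange interpolation. Tangent families can be combined by partitions of unity in $s$. Positive families exist: near any given $s$ we can take $D_s(P_+)P_--D_s(P_-)P_+$, then patch and normalize.

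\begin{prop}\label{extension}
For every tangent family there is a smooth symmetric function $G$ on $\R^n$ which vanishes on $S$ and whose derivative at $A$ is $P_s'(A)$. If the family is positive, $G$ can be chosen admissible.
\end{prop}

\begin{proof}
Put $T(s)=\tr P_s(A)$, extend $P_s$ and $T$ smoothly to $s\in\R$, and define
\[
G_1(y)=\sum_iP_{\sigma(y)}(y_i)-T(\sigma(y)).
\]
On $S$ we have $G_1=0$ and $\partial_iG_1=P_s'(y_i)-D_s(P_s)\,\partial_i\sigma=P_s'(y_i)$. This proves the first statement.

Suppose that the family is positive. Choose $b_0>0$ so small that $B_1=G_1-b_0\sum y_i$ has positive partial derivatives on $S$. Write $y\le y'$ if $y_i\le y_i'$ for all $i$. If $y,y'\in S$ and $y\le y'$, the same inequalities hold after ordering the entries. By part 1 of Proposition \ref{profile} both points belong to the same $\theta$, and then $y=y'$ because their sums agree.

It follows that $S$ has a compact symmetric neighbourhood $\mathcal N$ on which $\partial_iB_1>0$ and $B_1$ is nondecreasing for this partial order. Otherwise there would be pairs $y^k\le y'^k$ approaching $S$ with $B_1(y^k)>B_1(y'^k)$. A subsequence would have a common limit in $S$, contradicting $\partial_iB_1>0$ near that point.

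Define
\[
B_2(y)=\max\Big\{\min_{\mathcal N}B_1,\ \sup\{B_1(y'):y'\in\mathcal N,\ y'\le y\}\Big\}.
\]
This function is bounded, symmetric and nondecreasing, and it equals $B_1$ on $\mathcal N$. Let $B_3$ be its convolution with a radial mollifier. Let $\chi$ and $\tilde\chi$ be symmetric cutoff functions with compact support, where $\chi=1$ near $S$, $\chi$ is supported in the interior of $\mathcal N$, and $\tilde\chi=1$ on $\mathcal N$. Set
\[
G=b_0\sum y_i+\chi B_1+(1-\chi)\tilde\chi B_3 .
\]
Then $G=G_1$ near $S$, and $G=b_0\sum y_i$ outside a compact set. Moreover
\[
\partial_iG\ge b_0-|\nabla\chi|\,|B_1-B_3|-|\nabla\tilde\chi|\max_{\mathcal N}|B_1|\ge\frac{b_0}2
\]
if the mollifier is concentrated enough and $\tilde\chi$ varies slowly enough.
\end{proof}

\subsection{The kernel of the linearized operator}

A positive family defines a smooth elliptic operator on $\Sn$, which commutes with $O(m)$, with conjugation and with $z\mapsto e^{ia}z$:
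\[
\cL W=\tr\big(P_s'(A)\,\nabla^2W\big)+cW .
\]
It is the linearization of $G(\nabla^2V+cVI)$ at $v$. By Lemma \ref{hess}, on $O(m)$-invariant functions
\begin{equation}\label{Lform}
\cL W=a_0W_{\theta\theta}+bW_\theta+\gamma W_{\varphi\varphi}+cW,\qquad b=\sum_{j=1}^4a_jk_j,\quad \gamma=\sum_{j=1}^4a_jg_j .
\end{equation}
Let $\varpi=a_0^{-1}\exp\int(b/a_0)$. Since $R_0=R_1$ at $\theta=0$ and $R_0=R_4$ at $\theta=\pi/4$, we have
\[
\frac b{a_0}=\frac{m-2}\theta+O(1)\quad\text{near }0,\qquad \frac b{a_0}=-\frac1{\pi/4-\theta}+O(1)\quad\text{near }\frac\pi4 .
\]
Thus $a_0\varpi$ tends to zero at both endpoints, and $\cL$ is symmetric on invariant $C^2$ functions for the product
\[
\langle W,\tilde W\rangle=\int_0^{\pi/4}\!\!\int_0^\pi W\tilde W\,\varpi\,d\varphi\,d\theta .
\]
So its eigenvalues on invariant functions are real and semisimple. By Fourier decomposition, the kernel is spanned by smooth functions $w(\theta)\cos l\varphi$, with $l\ge0$ even and
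\begin{equation}\label{ode}
a_0w''+bw'+(c-l^2\gamma)w=0 .
\end{equation}
For each $l$ there is at most one such function up to a factor, because $a_0\varpi(w\tilde w'-w'\tilde w)$ is constant for two solutions and tends to zero at $\theta=0$. The kernel therefore has an orthonormal basis
\[
\phi_l=w_l(\theta)\cos l\varphi,\qquad l\in\cK,
\]
where $\cK$ is a finite set of even nonnegative integers.

\begin{prop}\label{kernel}
For every $d$ there is a positive family for which $\cK$ has at least $d$ elements and the functions $w_l$, $l\in\cK$, are algebraically independent on some open interval $J$ with closure in $(0,\theta_1)$.
\end{prop}

\begin{proof}
We start from any positive family and change it on a compact interval $I\subset(0,\theta_1)$. Fix $\gamma_*>0$ with $8\gamma_*<\beta$ and $8d^2\gamma_*<c$, and choose $I$ so that $\sin2\theta<\gamma_*$ on $I$.

\begin{cla*}
For all constants $\gamma\in[\gamma_*,2\gamma_*]$ and all sufficiently small constants $a_0>0$, there are positive weights on $I$ for which \eqref{Lform} has these coefficients and $b=0$. They depend smoothly on $\theta$, $a_0$ and $\gamma$.
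\end{cla*}

The conditions $\sum a_j=1$, $b=0$, $\sum a_jg_j=\gamma$ and \eqref{tangent} are four linear equations for $a_1,\dots,a_4$. By \eqref{Rprime} and Lemma \ref{hess} they have a unique solution. By compactness it is enough to check that the solution is positive when $a_0=0$. In that case \eqref{tangent} becomes $\sum a_jk_j^2=\beta$. Using \eqref{ident} and $k_1k_3=-1$ we find
\[
a_2g_2-a_4g_4=\frac{1-\beta}4\sin2\theta,\qquad a_2g_2+a_4g_4=\gamma .
\]
Hence $a_2,a_4>0$, and $a_2+a_4\le4\gamma<\beta$. Since $k_2/g_2=-k_4/g_4=2\cos2\theta$, the number $e=a_2k_2+a_4k_4=(1-\beta)\sin\theta\cos\theta\cos2\theta$ lies between $0$ and $(1-\beta)\tan\theta$. The first two equations now give
\begin{align*}
(k_1-k_3)\,a_1&=(1-a_2-a_4)\tan\theta-e>0,\\
(k_1-k_3)\,a_3&=(1-a_2-a_4)\cot\theta+e>0,
\end{align*}
which proves the claim.

\medskip
We shall put $l=0,2,\dots,2d-2$ into $\cK$. For each such $l$, solve $\cL W=0$ with boundary values $\cos l\varphi$ in thin tubes around $\{\theta=0\}$ and $\{\theta=\pi/4\}$, disjoint from $\{\theta\in I\}$. These Dirichlet problems are uniquely solvable, since the maximum principle holds on domains of small volume \cite{BNV}. By uniqueness and symmetry the solutions have the form $w(\theta)\cos l\varphi$. We continue them by \eqref{ode} up to the two endpoints of $I$. The Pr\"ufer angle $\vartheta=\arg(w'+iw)$ of a solution of \eqref{ode} satisfies
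\begin{equation}\label{prufer}
\vartheta'=\cos^2\vartheta+\frac b{a_0}\sin\vartheta\cos\vartheta+\frac{c-l^2\gamma}{a_0}\sin^2\vartheta .
\end{equation}
Let $\Delta_l$ be the increase over $I$ of the angle of the solution coming from the left. Then $l\in\cK$ as soon as $\Delta_l\in\Delta_l^*+\pi\mathbb Z$, where $\Delta_l^*$ does not depend on the weights on $I$.

The functions $\gamma\mapsto\sqrt{c-l^2\gamma}$, $l=0,2,4,\dots$, are linearly independent on every interval, as one sees by analytic continuation around their distinct branch points. We can therefore choose $\gamma_1,\dots,\gamma_d\in[\gamma_*,2\gamma_*]$ so that the matrix
\[
T_{li}=\frac{|I|}d\sqrt{c-l^2\gamma_i},\qquad l=0,2,\dots,2d-2,\quad i=1,\dots,d,
\]
is invertible. By avoiding a countable set, we can also arrange that the complex numbers $\sqrt{c-l^2\gamma_1}$, for all even $l\ge0$, are linearly independent over $\mathbb Q$.

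Divide $I$ into equal intervals $I_1,\dots,I_d$. For $\Omega\in(\Omega_0,\infty)^d$, with $\Omega_0$ large, use on $I_i$ the weights of the claim with $a_0=\Omega_i^{-2}$ and $\gamma=\gamma_i$. There \eqref{ode} reads
\[
w''+\Omega_i^2(c-l^2\gamma_i)\,w=0 .
\]
The angle $\vartheta$ stays in the same quadrant as the uniformly rotating angle $\arg\big(w'+i\Omega_i\sqrt{c-l^2\gamma_i}\,w\big)$. Hence $|\Delta_l(\Omega)-(T\Omega)_l|\le d\pi$. The set $T((\Omega_0,\infty)^d)$ is a translate of an open cone, so it contains a closed cube $C$ of half side $(d+2)\pi$.

The weights so far are discontinuous. We interpolate between them and the original family by a cutoff function which is supported in the interiors of the $I_i$ and equals $1$ outside a set of small measure. This gives smooth positive families. For $\Omega\in T^{-1}C$ the coefficients of \eqref{prufer} are uniformly bounded. By Gronwall's inequality we can thus fix the cutoff so that the continuous map $\Delta$ satisfies
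\[
|\Delta_l(\Omega)-(T\Omega)_l|\le(d+1)\pi\qquad\text{on }T^{-1}C .
\]
Choose the representatives $\Delta_l^*$ within $\pi$ of the coordinates of the centre of $C$. Then $y\mapsto y+\Delta^*-\Delta(T^{-1}y)$ maps $C$ into itself. By Brouwer's theorem $\Delta(\Omega)=\Delta^*$ for some $\Omega$, and we fix the corresponding family.

Let $J\subset I_1$ be an open interval on which the cutoff equals $1$. For every $l\in\cK$ we have
\[
w_l=C_lX_l+C_l'X_l^{-1},\qquad X_l=\exp\big(i\Omega_1\sqrt{c-l^2\gamma_1}\,\theta\big)
\]
on $J$, with $(C_l,C_l')\ne(0,0)$. By the choice of $\gamma_1$, distinct Laurent monomials in the $X_l$ are exponentials with distinct exponents, hence linearly independent. A polynomial relation among the $w_l$ would therefore remain true with the $X_l$ as independent variables. Since each $C_lX_l+C_l'X_l^{-1}$ takes infinitely many values, the polynomial is zero.
\end{proof}

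\section{Dynamics near the profile}

We apply Proposition \ref{kernel} with $d=2\dim Q+1$ and let $G$ be the admissible function given by Proposition \ref{extension}. It depends only on $n$, $\alpha$ and $\dim Q$. We identify $x\in\R^{\cK}$ with the element $W_x=\sum x_l\phi_l$ of the kernel, and write $\Pi W=(\langle W,\phi_l\rangle)_{l\in\cK}$. Functions of $\theta\in J$ are also regarded as functions of $s$.

By \eqref{Rprime} and Lemma \ref{hess}, on $\bar J$ we can find weights with $a_0=0$ which satisfy \eqref{tangent} and $\sum a_jk_j=0$, and for which the pair $(\sum a_j,\sum a_jg_j)$ is $(1/c,0)$ or $(0,1)$. Proposition \ref{extension} then gives two smooth symmetric functions $N_1,N_2$, vanishing on $S$, such that for invariant $W$ and $\theta\in J$
\begin{equation}\label{read}
\frac d{d\delta}\Big|_{\delta=0}(N_1,N_2)\big(A+\delta(\nabla^2W+cWI)\big)=(W,W_{\varphi\varphi}).
\end{equation}
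Thus $\sigma$, $N_1$ and $N_2$ let a function of the curvatures depend on $\theta$, $W$ and $W_{\varphi\varphi}$.

\subsection{Polynomial vector fields}

\begin{prop}\label{poly}
Let $\Xi$ be a vector field on $\R^{\cK}$ whose components have the form
\begin{equation}\label{form}
\Xi_l(x)=x_l\,p_l\big((x_i^2)_{i\in\cK}\big),
\end{equation}
with polynomials $p_l$. Then there is a polynomial $\Theta(s,y_1,y_2)$ in $(y_1,y_2)$, without constant term and with coefficients in $C_c^\infty(J)$, such that
\[
\alpha\,\Pi\big[\Theta(s,W_x,\partial_\varphi^2W_x)\big]=\Xi(x)\qquad\text{for all }x .
\]
\end{prop}

\begin{proof}
By linearity we may assume that $\Xi$ has one nonzero component $\Xi_l=x^{\bj}/x_l$, where all entries of the multi-index $\bj$ are even and $j_l>0$. Let $k=|\bj|$. For $\chi\in C_c^\infty(J)$ consider
\[
E(x)=\langle\chi,W_x^k\rangle=\sum_{|\bj'|=k}\binom k{\bj'}x^{\bj'}\int_J\chi\,w^{\bj'}\varpi\,d\theta\int_0^\pi\prod_{i\in\cK}(\cos i\varphi)^{j_i'}\,d\varphi .
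\]
The monomials $w^{\bj'}$ are linearly independent on $J$, and the last integral is positive for $\bj'=\bj$. So we can choose $\chi$ with $E(x)=x^{\bj}$.

For $a\ge0$ we have $W_x-a\,\partial_\varphi^2W_x=W_{x(a)}$, where $x(a)_i=(1+ai^2)x_i$. Therefore
\[
\big\langle\chi\,(W_x-a\,\partial_\varphi^2W_x)^{k-1},\phi_i\big\rangle=\frac1k(\partial_iE)(x(a))=C(a)\,\frac{j_i}{1+ai^2}\,\frac{x^{\bj}}{x_i},
\]
with $C(a)>0$ independent of $i$. The functions $a\mapsto(1+ai^2)^{-1}$, $i\in\cK$, are linearly independent, so the vectors $((1+ai^2)^{-1})_{i\in\cK}$ span $\R^{\cK}$. A finite linear combination of the functions $\chi\,(y_1-ay_2)^{k-1}$ thus has the required property.
\end{proof}

\subsection{Reduction to a centre manifold}

Let $\Xi^1,\dots,\Xi^M$ be fields of the form \eqref{form}. Let $\Theta_1,\dots,\Theta_M$ be the corresponding functions from Proposition \ref{poly}, multiplied by a cutoff function of $(y_1,y_2)$ equal to $1$ near the origin. Let $\chi_0$ be a symmetric cutoff function on $\R^n$ equal to $1$ near $S$. For $\lambda\in\R^M$ and $0<\delta\le1$ we define
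\[
G_{\lambda,\delta}=G+\delta\,\chi_0\sum_{i=1}^M\lambda_i\,\Theta_i\Big(\sigma,\frac{N_1}\delta,\frac{N_2}\delta\Big).
\]
The added term has support in a fixed ball, and its gradient is $O(|\lambda|)$ uniformly in $\delta$. For small $\lambda$, then, $G_{\lambda,\delta}$ is admissible, with $L$ independent of $(\lambda,\delta)$ and with $\Lambda$ at most twice that of $G$. For small $\delta$ we let $f_{\lambda,\delta}$ be the speed given by Lemma \ref{speed} with $\epsilon=\delta^3$.

We look for invariant solutions of \eqref{resc} of the form $V=v+\delta W$. By \eqref{expand},
\[
\cY=A+\delta\big(\nabla^2W+(cW-\beta W_\tau)I\big)+O(\delta^3).
\]
Since $G$, $N_1$ and $N_2$ vanish at $A$, the quotients $G(\cY)/\delta$ and $N_i(\cY)/\delta$ extend to smooth functions of $(\delta,z,W,W_\tau,\nabla^2W)$ across $\delta=0$. For small $\delta$ the equation $G_{\lambda,\delta}(\cY)=0$ is
\[
\frac{G(\cY)}\delta+\sum_i\lambda_i\,\Theta_i\Big(\sigma(\cY),\frac{N_1(\cY)}\delta,\frac{N_2(\cY)}\delta\Big)=0 ,
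\]
and at $\lambda=0$, $\delta=0$ it reduces to $\cL W-\beta W_\tau=0$. By the implicit function theorem, for small $(\lambda,\delta)$ and bounded $(W,\nabla^2W)$ we can write it as
\begin{equation}\label{pde}
W_\tau=\alpha\cL W+\cR(W,\lambda,\delta),
\end{equation}
where $\cR$ is a smooth function of $(z,W,\nabla^2W,\lambda,\delta)$. We have $\cR(W,0,0)=0$. Since $\Theta_i(s,0,0)=0$, we also have $\cR(0,\lambda,\delta)=O(\delta^2)$. So $\cR$ vanishes at the origin together with its first derivative. By \eqref{read}, for small $x$,
\begin{equation}\label{dlambda}
\partial_{\lambda_i}\cR(W_x,0,0)=\alpha\,\Theta_i(s,W_x,\partial_\varphi^2W_x).
\end{equation}

We regard \eqref{pde} as an evolution equation in the little H\"older spaces $h^{2,1/2}\subset h^{0,1/2}$ of invariant functions, with $(\lambda,\delta)$ as additional unknowns constant in time. The map $\cR$ is smooth between these spaces. The operator $\cL$ generates an analytic semigroup with continuous maximal regularity \cite{DG} and has compact resolvent. Its only spectral value on the imaginary axis is the semisimple eigenvalue $0$, with spectral projection $\Pi$.

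The centre manifold theorem \cite{VI}, see also \cite{DL} and \cite[Chapter 9]{Lu}, gives the following. There is a map $\psi(x,\lambda,\delta)$ of class $C^{r+2}$, defined near the origin and with values in $h^{2,1/2}\cap\ker\Pi$, whose graph contains all small equilibria and has this property: whenever $x(\tau)$ solves
\begin{equation}\label{reduced}
\dot x=Z(x,\lambda,\delta):=\Pi\,\cR\big(W_x+\psi(x,\lambda,\delta),\lambda,\delta\big)
\end{equation}
in the domain of $\psi$, the function $W_x+\psi(x,\lambda,\delta)$ solves \eqref{pde}.

For $\lambda=0$ and $\delta=0$ every $W_x$ is an equilibrium, so $\psi(x,0,0)=0$ and $Z(x,0,0)=0$. As $\cR(\cdot,0,0)$ vanishes identically, \eqref{dlambda} and Proposition \ref{poly} give $\partial_{\lambda_i}Z(x,0,0)=\Xi^i(x)$. Hence there is a ball $B$ about $0\in\R^{\cK}$ such that, for \emph{every} $\lambda^*\in\R^M$,
\begin{equation}\label{limit}
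\frac1\omega\,Z(\cdot,\omega\lambda^*,\omega^2)\longrightarrow\sum_i\lambda_i^*\,\Xi^i\qquad\text{in }C^r(B)\text{ as }\omega\to0 .
\end{equation}

\subsection{Realization of the vector field}

We can now prove Theorem \ref{main}.

\begin{proof}
Since $\cK$ has at least $2\dim Q+1$ elements, we can embed $Q$ in the open positive orthant of $\R^{\cK}$. Let $\mathcal U$ be a closed tubular neighbourhood of $Q$ in the orthant. We extend $\xi$ to a field $Z_0$ on $\mathcal U$ by lifting it with a metric connection of the normal bundle and subtracting a large multiple of the radial field of the fibres. Then $Q$ is $r$-normally hyperbolic for $Z_0$. By the persistence theorem \cite{F,HPS}, $Z_0$ has an open neighbourhood $\mathcal V$ in $C^r(\mathcal U)$ with the following property. Every field in $\mathcal V$ has an invariant manifold in $\mathcal U$ which is a $C^r$ normal graph over $Q$, and the field that it induces on $Q$ is within $\eta$ of $\xi$ in $C^r$.

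The functions $x_i^2$ are coordinates on the orthant. By the Weierstrass theorem, $\mathcal V$ therefore contains a field $Z_1$ of the form \eqref{form}. Let $\Xi^1,\dots,\Xi^M$ be its monomials, and apply \S4.2 to them. Choose $r_1>0$ with $r_1\mathcal U\subset B$. The field $r_1Z_1(x/r_1)$ is again a linear combination $\sum\lambda_i^*\Xi^i$. We set
\[
\lambda=\omega\lambda^*,\qquad\delta=\omega^2,\qquad f=f_{\lambda,\delta}.
\]
By \eqref{limit}, for small $\omega>0$ the field $x\mapsto(\omega r_1)^{-1}Z(r_1x,\lambda,\delta)$ belongs to $\mathcal V$. We obtain a $C^r$ embedding $q\mapsto x(q)$ of $Q$ into $r_1\mathcal U$, and a field $\tilde\xi$ with $\|\tilde\xi-\xi\|_{C^r}<\eta$, such that $x(q(\omega\tau))$ solves \eqref{reduced} for every integral curve $q(\cdot)$ of $\tilde\xi$.

Let $\Sigma_q$ be the hypersurface with support function
\[
U_q=1+\delta^3\Big(v+\delta\big(W_{x(q)}+\psi(x(q),\lambda,\delta)\big)\Big).
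\]
Then $U_{q(\omega\tau)}$ solves the rescaled flow for all $\tau\in\R$, and is smooth by parabolic regularity \cite[Chapter 8]{Lu}. This proves part 1. The principal curvatures of $\Sigma_q$ are $1+O(\delta^3)$. For small $\omega$ this gives strict convexity and the pinching in part 2, and Lemma \ref{speed} gives part 3.

It remains to show that the hypersurfaces are pairwise non-similar. Along a solution we have $U-U_\tau=f$, so the eigenvalues of $\cY$ are $(1-\kappa_if^{-\beta})/\epsilon$. They are unchanged by similarities, and so is the spherical measure $dz$ of the Gauss image. Since the functions $w_l^2$ are linearly independent on $J$, we can choose $\chi_l\in C_c^\infty(J)$ with $\int_{\Sn}\chi_lW_x^2\,dz=x_l^2$ for all $x$. The numbers
\[
E_l=\int_{\Sn}\chi_l\big(\sigma(\cY)\big)\Big(\frac{N_1(\cY)}\delta\Big)^2dz,\qquad l\in\cK,
\]
are then similarity invariants of $\Sigma_q$. Evaluated on $W=W_x+\psi(x,\lambda,\delta)$, with $W_\tau$ given by \eqref{pde}, they are $C^1$ functions of $(x,\lambda,\delta)$. By \eqref{read} they equal $x_l^2$ at $\lambda=0$, $\delta=0$. The map $x\mapsto(x_l^2)_{l\in\cK}$ is an embedding of the compact set $r_1\mathcal U$. Hence $x\mapsto(E_l)_{l\in\cK}$ is injective on $r_1\mathcal U$ for small $\omega$, and $\Sigma_q$ is similar to $\Sigma_{q'}$ only if $q=q'$.
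\end{proof}

\end{document}
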